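\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[General higher order elliptic equations]
{The critical dimension for the Gidas--Spruck theorems for general elliptic operators of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m\ge2$. We prove that the subcritical Liouville theorem for $\cL u=u^p$ holds for every homogeneous elliptic operator $\cL$ of order $2m$ in $\R^N$ if and only if $N\le 2m+2$. Subcritical a priori bounds for positive solutions hold for every fourth order Dirichlet problem if and only if $N\le6$. The counterexamples are positive solutions which are periodic in one variable.
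\end{abstract}

\maketitle

\section{Introduction}

This paper concerns nonnegative solutions of
$$\cL u=u^p\quad\mbox{in }\R^N.\leqno(P)$$
Here $p>1$ and $\cL=\Pi(-i\nabla)$, where $\Pi$ is any real homogeneous polynomial of degree $2m$ which is positive on $\R^N\setminus\{0\}$.

Equation (P) is the blow-up limit of the Dirichlet problem
$$\left\{\begin{array}{ll}\mathcal Au=u^p&\mbox{in }\Omega,\\
u=\partial_\nu u=\dots=\partial_\nu^{m-1}u=0&\mbox{on }\partial\Omega,\end{array}\right.\leqno(Q)$$
where $\Omega\subset\R^N$ is a smooth bounded domain and $\mathcal A$ is a linear operator of order $2m$ with real coefficients in $C^\infty(\overline\Omega)$ and positive principal symbol on $\overline\Omega$. Solutions are of class $C^{2m}$, up to the boundary if there is one. Our standing assumptions and notation are
\begin{equation}\label{1.1}
m\ge2,\qquad a:=N-2m\ge1,\qquad p_s:=\frac{N+2m}{N-2m},\qquad\beta:=\frac{2m}{p-1}.
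\end{equation}

For $\cL=(-\Delta)^m$ and $1<p<p_s$, (P) has no positive solution. This is due to Gidas and Spruck \cite{GS1} for $m=1$, to Lin \cite{Lin} for $m=2$ and to Wei and Xu \cite{WX} in general. The corresponding a priori bounds for (Q) were obtained in \cite{GS2} for all second order operators, and by Reichel and Weth \cite{RW} when the principal part of $\mathcal A$ is a power of a second order operator.

Guo, Wan and Wang \cite{GWW} asked whether the Sobolev exponent remains the threshold for $\Delta(|x|^\alpha\Delta u)=|x|^lu^p$, a fourth order equation to which moving planes do not apply. Together with \cite[Lemma 4.2]{GWW}, the proof of the H\'enon--Lane--Emden conjecture announced in \cite{OA} answers their question affirmatively. See \cite{Le,LLZ} for polyharmonic and fractional versions of that conjecture.

All these results rest on special properties of the Laplacian. For a general $\cL$, test functions give nonexistence for $p\le\frac N{N-2m}$ (see \cite{MP}), and we know of no result between this exponent and $p_s$. Thus the general form of the question remains.

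{\it {\bf Question.} Do the two theorems of Gidas and Spruck hold for $1<p<p_s$ for every elliptic operator of order $2m$?}

The answer depends on the dimension.

\begin{thm}\label{t1}
Equation (P) has only the trivial nonnegative solution, for every $\cL$ and every $p\in(1,p_s)$, if and only if $N\le2m+2$.
\end{thm}

\begin{thm}\label{t2}
Let $m=2$. The set of nonnegative solutions of (Q) is bounded in $L^\infty(\Omega)$, for every $\Omega$, every $\mathcal A$ and every $p\in(1,p_s)$, if and only if $N\le6$.
\end{thm}

The main point is the following existence theorem. We write $x=(x',x_N)\in\R^{N-1}\times\R$ and $\jb x=(1+|x|^2)^{1/2}$. A function of $(|x'|,x_N)$ is called axisymmetric.

\begin{thm}\label{t3}
Let $N\ge2m+3$. There are an operator $\cL$ and $\epsilon>0$ such that the following holds whenever $|p-p_s|\le\epsilon$.

(i) (P) has an axisymmetric solution, periodic in $x_N$, with
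$$c\jb{x'}^{2m+1-N}\le u(x)\le C\jb{x'}^{2m+1-N},\qquad c>0.$$

(ii) The Dirichlet problem for $\cL u=u^p$ in the solid torus $\{|x'|<1\}\times\R/\Z$ has positive solutions $u_k$ with $\max u_k\to\infty$.

For $m=2$ one can take $\cL=\Delta^2-\eta\,\Delta_{x'}\partial_{x_N}^2$ with any $\eta$ larger than, and sufficiently close to, $4\sin^2\frac{\pi}{N-3}$.
\end{thm}

So a perturbation of $\Delta^2$ of size $O(N^{-2})$ destroys Lin's theorem. In the other direction we prove two Liouville theorems.

\begin{thm}\label{t4}
If $1<p<p_s$ and $(N-2m-1)p<N-1$, then every nonnegative solution of (P) vanishes.
\end{thm}

For $N\le2m+2$ the second condition follows from the first.

\begin{thm}\label{t5}
Let $m=2$, $N\in\{5,6\}$ and $1<p<p_s$. Every bounded nonnegative solution of $\cL u=u^p$ in a half-space, with $u=|\nabla u|=0$ on the boundary, vanishes.
\end{thm}

Let $\Gamma$ be the fundamental solution of $\cL$ with Fourier transform $1/\Pi$. It is even, smooth away from $0$ and homogeneous of degree $-a$. Maz'ya and Nazarov \cite{MN} found that $\Gamma$ may change sign; see also \cite{Da,GRS}. For $m=2$ and $N\ge8$, our operators are theirs up to a dilation of $x_N$. We work just after the sign change appears.

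\begin{prop}\label{p1}
Let $a\ge3$. There is a smooth family $\Pi_\delta$, $0\le\delta\le\delta_0$, of symbols as above, polynomial in $|\xi'|^2$ and $\xi_N^2$ and with $\Pi_\delta(\xi',0)=|\xi'|^{2m}$, whose fundamental solutions satisfy
\begin{equation}\label{1.2}
\Gamma_0(x)\ge c|x'|^2|x|^{-a-2},\qquad|\Gamma_\delta(x)-\Gamma_0(x)|\le C\delta|x|^{-a},
\end{equation}
\begin{equation}\label{1.3}
\Gamma_\delta(x)=|x_N|^{-a}\gamma\Big(\frac{|x'|^2}{x_N^2},\delta\Big),\qquad\gamma(s,\delta)=\kappa(s-\delta)+O(s^2+\delta^2),
\end{equation}
where $\gamma$ is smooth and $\kappa>0$.
\end{prop}

Informally, the solution in Theorem \ref{t3} is a chain of Sobolev extremals on the $x_N$-axis, with spacing $\delta^{-1/2}$. By \eqref{1.3}, thin extremals repel each other and thick ones attract. The Pohozaev identity forces their mean square distance from the axis to be close to
\begin{equation}\label{1.4}
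\varrho_*:=\frac{a\,\zeta(a)}{2(a+2)\,\zeta(a+2)}>\frac13\qquad(a\ge3),
\end{equation}
where $\zeta$ is the Riemann zeta function. (For $a=3$ use $\zeta(3)>1.2$ and $\zeta(5)<1.04$.) The chain is positive as soon as this mean square exceeds $3/\pi^2$, and $3/\pi^2<1/3$.

Periodic arrays of bubbles are familiar from \cite{LWX}. Here nothing is known about uniqueness or nondegeneracy of the extremals. We therefore use a local deformation argument in the spirit of \cite{BJ}, with the nonlinear power method \cite{Bo} as the deformation. The proof of Theorem \ref{t4} adapts the selection of good spheres of Serrin and Zou \cite{SZ} and Souplet \cite{So}. Theorem \ref{t3} shows that the dimensional restriction of that method is genuine for general operators.

Our construction gives only a small interval of exponents, and Theorem \ref{t5} is limited to order four.

{\it {\bf Open problem.} For $N\ge2m+3$, what is the infimum of the exponents $p$ for which (P) has a positive solution for some $\cL$? Do the a priori bounds for (Q) hold when $m\ge3$ and $N\le2m+2$?}

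The letters $c$ and $C$ stand for positive constants whose values may vary.

\section{Fundamental solutions and proof of Proposition \ref{p1}}

Let $b>0$, $0<\theta<3\pi/4$ and $z=e^{i\theta}$. Put
$$X=|\xi'|^2+z\xi_N^2,\qquad Y=|\xi'|^2+b\xi_N^2,\qquad\Pi=|X|^2Y^{m-2}.$$
Since $\im((z-b)\overline X)=Y\sin\theta$, we have, with $z_t=tz+(1-t)b$,
$$\frac1\Pi=\frac1{\sin\theta}\im\frac{z-b}{XY^{m-1}}
=\frac{m-1}{\sin\theta}\im\int_0^1\frac{(z-b)(1-t)^{m-2}}{(|\xi'|^2+z_t\xi_N^2)^m}\,dt.$$
For $\lambda>0$ the inverse Fourier transform of $(|\xi'|^2+\lambda\xi_N^2)^{-m}$ is a fixed positive multiple of $\lambda^{(a-1)/2}(\lambda|x'|^2+x_N^2)^{-a/2}$. By analytic continuation this holds for $\lambda\in\mathbb C\setminus(-\infty,0]$. Hence
\begin{equation}\label{2.1}
\Gamma(x)=\frac{c}{\sin\theta}\im\int_0^1(z-b)(1-t)^{m-2}z_t^{\frac{a-1}2}(z_t|x'|^2+x_N^2)^{-\frac a2}\,dt .
\end{equation}
For $|x|=1$ the integrand is $O(t^{-1/2})$, so the right side is continuous in $(x,\theta,b)$ up to $b=0$. Let $g(s,\theta,b)$ be its value at $|x'|^2=s$, $x_N=1$. Then $g$, $g_s$ and $g_\theta$ are continuous up to $b=0$, and $g$ is smooth for $b>0$.

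Take $b=0$ and $\theta=\theta_0:=\frac{2\pi}{a+1}$. Then $z^{(a+1)/2}=-1$, and the imaginary part of the integrand is
$$-(1-t)^{m-2}\,t^{\frac{a-1}2}\,\im\,(tz|x'|^2+x_N^2)^{-\frac a2}.$$
It is positive for $x'\ne0$, because the argument of $tz|x'|^2+x_N^2$ lies in $(0,\theta_0]$ and $a\theta_0/2<\pi$. The same formula gives $g_s(0,\theta_0,0)>0$. Moreover, $g(0,\theta,0)$ is a positive multiple of $\sin(\frac{a+1}2\theta)/\sin\theta$. So $g=0$ and $g_\theta<0$ at $(0,\theta_0,0)$.

By continuity, for a small fixed $b>0$ there is $\theta_b$ near $\theta_0$ such that $g=0$, $g_s>0$ and $g_\theta<0$ at $(0,\theta_b,b)$, and $\Gamma>0$ off the axis. Set $\theta=\theta_b+\delta\,g_s/|g_\theta|$ and $\kappa=g_s$, the derivatives being taken at this point. Then \eqref{1.2} and \eqref{1.3} follow. \qed

For $m=2$ the symbol does not depend on $b$. Thus $\theta_b=\frac{2\pi}{N-3}$ and
\begin{equation}\label{2.2}
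\Pi=|\xi|^4-4\sin^2(\theta/2)\,|\xi'|^2\xi_N^2 .
\end{equation}

\section{The Green operator of a wide cylinder}

In this section and the next, $a\ge3$, $L$ is a large real number and
$$\delta=L^{-2},\quad\cL=\Pi_\delta(-i\nabla),\quad|p-p_s|\le L^{-a-3},\quad r=\frac{p+1}p,\quad r_s=\frac{2N}{N+2m},\quad\varepsilon=2\kappa L^{-a-2}.$$
We identify $Z=\R^{N-1}\times\R/L\Z$ with $\{|x_N|\le L/2\}$, so that $|x|$ is the distance to $0$ in $Z$. Let $D=\{x\in Z:|x'|<R\}$, where $R\ge R_L$ and $R_L$ is sufficiently large. Let $G$ be the inverse of $\cL$ on $H^m_0(D)$. It is symmetric and positive definite, and it commutes with rotations of $x'$ and translations of $x_N$. Put
$$J(f)=\|f\|_G^2=\int_Df\,Gf .$$
Functions on $D$ are extended by zero. Constants do not depend on $R$ or $p$, and they do not depend on $L$ unless they are written $C_L$. The symbol $o(1)$ refers to $L\to\infty$.

Since $N\ge a+4$, we have $a((a-1)p_s-N)=N(a-2)-a(a-1)\ge3a-8>0$. Fix $d$ with $N<d<(a-1)p_s$ and define on $Z$
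$$\omega=|x|^{-a}\Big(1+\frac{|x|}L\Big),\quad W=\jb x^{-a}\Big(1+\frac{|x|}L\Big),\quad w=\jb x^{-N-2m}\Big(1+\frac{|x|}L\Big)^{N+2m-d}.$$
Then $W^p\le Cw\le C\jb x^{-d}$ and $\int_{|x|<2L}\jb x^3w\le C$. For each fixed $c>0$, scaling by $L$ gives
\begin{equation}\label{3.1}
\begin{gathered}
\int_{|y|>cL}\big(L^{-a}w+wW+w^r\big)\,dy\le CL^{-N},\\
\sup_x\int_{|y|>cL}\omega(x-y)\Big(1+\frac L{|x-y|}\Big)w(y)\,dy\le CL^{-N}.
\end{gathered}
\end{equation}
Write $\mu(f)=\int f$. If $0\le f\le Aw$, then
\begin{equation}\label{3.2}
\omega*f\le C\big(\mu(f)+A\jb x^{N-d}\big)W,\qquad\frac{\omega}{|x|}*f\le CA\jb x^{-1}W,
\end{equation}
with $C$ independent of $A$. Indeed, this is clear for $|x|\le1$. For $|x|\ge1$, the set $|y|\le|x|/2$ contributes at most $C\mu(f)W$ to $\omega*f$. On its complement, $f\le CA|x|^{-d}$ and $f$ has mass at most $CA|x|^{N-d}$. There we distinguish $|x-y|\le|x|$ from $|x-y|>|x|$ and use $\int_{|y|<t}\omega\le Ct^{2m}$. The second estimate is proved in the same way.

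The fundamental solution of $\cL$ on $Z$ is $K(x)=\sum_{j\in\Z}\Gamma_\delta(x-jLe_N)$. By homogeneity and \eqref{1.2},
\begin{equation}\label{3.3}
|K|+|x||\nabla K|\le C\omega,\qquad K\ge\Big(c\frac{|x'|^2}{|x|^2}-\frac C{L^2}\Big)\omega .
\end{equation}
Let $H=K-\Gamma_\delta$. Applying \eqref{1.3} to the terms with $j\neq0$, we find for $|x|\le L/2$
\begin{equation}\label{3.4}
\begin{aligned}
H&=\varepsilon\big[\zeta(a+2)|x'|^2-\zeta(a)\big]+O(L^{-a-3}\jb x^3),\\
x\cdot\nabla H&=2\varepsilon\zeta(a+2)|x'|^2+O(L^{-a-3}\jb x^3).
\end{aligned}
\end{equation}

\begin{lem}\label{l31}
Let $f$ be axisymmetric on $D$ with $0\le f\le Aw$. Then, with $C$ independent of $A$,

(i) $|Gf-K*f|+|\nabla(Gf-K*f)|\le AL^{-2N}$ for $|x'|\le L$;

(ii) $|Gf|\le C(\mu(f)+A\jb x^{N-d})W$ in $D$, and $|\nabla Gf|\le CA\jb x^{-a-1}$ for $|x|\le L/2$.
\end{lem}

{\bf Proof.} We may take $A=1$. We fix $L$ and let $R\to\infty$. All limits below are uniform in $f$. A bar denotes the average in $x_N$.

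{\it Step 1. The averages.} On functions of $x'$ we have $\cL=(-\Delta_{x'})^m$, with fundamental solution $c_0|x'|^{1-a}$. By Boggio's formula (see \cite{GGS}), the Green function of the ball $|x'|<R$ is
\begin{equation}\label{3.5}
c_0|x'-y'|^{1-a}\,\Theta\Big(\frac{(R^2-|x'|^2)(R^2-|y'|^2)}{R^2|x'-y'|^2}\Big),\quad\Theta(t)=c\int_0^t\frac{s^{m-1}\,ds}{(1+s)^{(N-1)/2}},
\end{equation}
where $\Theta(\infty)=1$. Hence $0\le\overline{Gf}\le\overline{K*f}$, and the difference tends to $0$ locally uniformly. Being polyharmonic, it tends to $0$ in $C^1_{loc}$.

{\it Step 2. The remainders.} Put $k=K*f-\overline{K*f}$, $v=Gf-\overline{Gf}$ and $h=k-v$. For $|x'|\ge L$ we have $|D^jK|\le C_L|x'|^{1-a-j}$ for every $j$. Repeated use of the Poincar\'e inequality in $x_N$ shows that $K-\overline K$ and its derivatives decay faster than any power of $|x'|$. Thus $|D^jk|\le C_L\jb{x'}^{-d}$ for $j\le m$.

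Let $\chi(|x'|)$ be a cut-off function equal to $1$ near $\partial D$ and to $0$ for $|x'|<R-1$. We test $\cL h=0$ with $h-\chi k\in H_0^m(D)$, which has zero average, and obtain $\|h\|_{L^2(D)}^2\le C_LR^{N-2-2d}$. The ball $B_2(x)$ has at least $c\jb{x'}^{N-2}$ disjoint rotated copies, so
$$\|h\|_{L^2(D\cap B_2(x))}\le C_LR^{-d}\big(R/\jb{x'}\big)^{\frac{N-2}2}\le C_L\jb{x'}^{-d}.$$
The local estimates of \cite{ADN} now give $h\to0$ in $C^1_{loc}$ and $|D^jv|\le C_L\jb{x'}^{-d}$ for $j\le m$. Consequently
\begin{equation}\label{3.6}
Gf-K*f\to0\ \mbox{ in }C^1_{loc},\qquad|v|\le C_L\jb{x'}^{-d}\min\{1,R-|x'|\}^m .
\end{equation}
This proves (i), and (ii) follows for $|x'|\le L$ from \eqref{3.2} and \eqref{3.3}. For $|x'|\ge L$ we use $|Gf|\le|K*f|+\overline{K*f}+|h|$ and \eqref{3.2}. Here $|h|\le\jb x^{N-d}W$ for large $R$, since $|h|\le C_L\jb{x'}^{-d}$ and $h\to0$ locally uniformly. \qed

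Let $\cC_A$ be the set of axisymmetric $f\ge0$ on $D$ such that $\|f\|_r=1$ and some $x_N$-translate of $f$ is at most $Aw$. We say that $f$ is centered if $f\le Aw$. From now on, constants and the required size of $L$ and $R_L$ may depend on $A$. Put
$$\nu(f)=\int_{|x'|<L}|x'|^2f,\qquad\varrho(f)=\frac{\nu(f)}{\mu(f)}.$$
On $\cC_A$ both $\mu$ and $\nu$ lie between two positive constants, because $1=\int f^r\le C\mu(f)$ and a thin tube around the axis carries little mass.

\begin{lem}\label{l32}
If $f\in\cC_A$ is centered and $\varrho(f)\ge1/3$, then $K*f\ge cL^{-2}W$ in $Z$ and $Gf>0$ in $D$.
\end{lem}

{\bf Proof.} There are $M$ and $c$ such that, for every $x$, the set $\{|y|<M,\ |x'-y'|\ge c\jb{x'}\}$ carries $f$-mass at least $c$. By \eqref{3.2} and \eqref{3.3},
$$K*f\ge\Big(c\frac{\jb{x'}^2}{\jb x^2}-\frac C{L^2}\Big)W .$$
This gives the first claim except in a region of the form $|x'|\le C$, $x_N=Ls$, $c_1\le|s|\le1/2$. There we apply \eqref{3.1} for $|y|>c_1L/4$ and \eqref{1.3} for the other $y$. By axisymmetry the term $x'\cdot y'$ integrates to zero, and we obtain
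$$K*f(x)=\kappa\mu(f)L^{-a-2}\Big[\big(\varrho(f)+|x'|^2\big)\Sigma_{a+2}(s)-\Sigma_a(s)+O(L^{-1})\Big],$$
where $\Sigma_b(s)=\sum_{j\in\Z}|s-j|^{-b}$. Since $\log\Sigma_b$ is convex in $b$,
$$\frac{\Sigma_{a+2}}{\Sigma_a}\ge\frac{\Sigma_4}{\Sigma_2}=\pi^2\Big(\frac1{\sin^2\pi s}-\frac23\Big)\ge\frac{\pi^2}3>3 .$$
So the bracket is bounded below by a positive constant, and the first claim follows.

For $L\le|x'|<R$, formula \eqref{3.5} with $|y|<M$ gives
$$\overline{Gf}\ge cL^{-1}|x'|^{1-a-m}\min\{1,R-|x'|\}^m .$$
As $d>a+m-1$, \eqref{3.6} shows that $Gf>0$ for $|x'|\ge C_L$. For $|x'|\le C_L$ we use the first claim and the convergence in \eqref{3.6}. \qed

Define
$$\Phi(\varrho)=2\zeta(a+2)\varrho-\zeta(a),\qquad\Psi(\varrho)=\Phi(\varrho)-(\varrho_*/\varrho)^{a/2}\Phi(\varrho_*).$$
The function $\varrho^{a/2}\Phi(\varrho)$ has its unique minimum at $\varrho_*$. So $\Psi(\varrho_*)=0$ and $\Psi>0$ elsewhere. Put
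$$\mathcal E(f)=J(f)-\varepsilon\mu(f)^2\Psi(\varrho(f)).$$
The first part of the next lemma says that $\mathcal E$ is almost invariant under dilations.

\begin{lem}\label{l33}
(i) Let $f\in\cC_A$ be centered and $\frac14\le\lambda\le4$. Let $f_\lambda$ be the multiple of $(f1_{B_{L/16}})(\cdot/\lambda)$ with $\|f_\lambda\|_r=1$. Then $f_\lambda\in\cC_{A'}$ with $A'=A'(A)$, and
$$\varrho(f_\lambda)=\lambda^2\varrho(f)+O(L^{-2}),\qquad\mathcal E(f_\lambda)=\mathcal E(f)+O(L^{-a-3}).$$

(ii) For every $t>0$ there is $c>0$ such that, for large $L$, $f,g\in\cC_A$ and $\|f-g\|_G\le c$ imply $|\varrho(f)-\varrho(g)|<t$.
\end{lem}

{\bf Proof.} (i) Let $g\in\cC_A$ be centered and $\hat g=g1_{B_{cL}}$, with a fixed $c\le1/4$. By \eqref{3.1}, passing from $g$ to $\hat g$ changes $J$ and $\int g^r$ by $O(L^{-N})$, and $\mu$ and $\nu$ by $O(L^{-2})$. Also $|g^r-g^{r_s}|\le CL^{-a-3}g$, so $\|\hat g\|_{r_s}=1+O(L^{-a-3})$. By axisymmetry,
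$$\iint\hat g(x)\hat g(y)|x'-y'|^2\,dx\,dy=2\mu(\hat g)\nu(\hat g).$$
Hence Lemma \ref{l31}(i) and \eqref{3.4} give
$$\mathcal E(g)=\frac{\int\hat g\,(\Gamma_\delta*\hat g)}{\|\hat g\|_{r_s}^2}+\varepsilon\,\frac{\mu(\hat g)^2}{\|\hat g\|_{r_s}^2}\Big(\frac{\varrho_*}{\varrho(\hat g)}\Big)^{a/2}\Phi(\varrho_*)+O(L^{-a-3}).$$
Both main terms are unchanged if $\hat g$ is dilated or multiplied by a constant. We apply this to $f$ with $c=1/16$ and to $f_\lambda$ with $c=1/4$. The other assertions are immediate.

(ii) Center $f$, and let $0\le\chi\le1$ be a smooth cut-off function equal to $1$ on a large fixed ball. For $\psi=\chi$ and $\psi=|x'|^2\chi$ we have
$$\Big|\int(f-g)\psi\Big|\le\|f-g\|_G\Big(\int\psi\,\cL\psi\Big)^{1/2}.$$
Since the tails of $f$ are uniformly small and $g\ge0$, the differences $\mu(f)-\mu(g)$ and $\nu(f)-\nu(g)$ are less than any given positive number when $c$ is small. Now exchange $f$ and $g$. \qed

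\section{Subcritical positive solutions: Proof of Theorem \ref{t3}}

For $f\in\cC_A$, H\"older's inequality gives $\|(Gf)_+\|_{p+1}\ge J(f)>0$. Put
$$Tf=\frac{(Gf)_+^p}{\|(Gf)_+\|_{p+1}^p}.$$
Then $\|Tf\|_r=1$ and $\int Tf\,Gf=\|(Gf)_+\|_{p+1}\ge J(f)$. Therefore
\begin{equation}\label{4.1}
J(Tf)-J(f)\ge\|Tf-f\|_G^2 .
\end{equation}
We look for a fixed point of $T$. Let
$$S=\sup\Big\{\int_{\R^N}F\,(\Gamma_0*F):\ F\mbox{ axisymmetric},\ \|F\|_{r_s}=1\Big\},$$
and let $\cM$ be the set of nonnegative maximizers. On $\cM$ we define $\varrho(F)=\int|x'|^2F/\int F$. By Lemma \ref{lA} in the Appendix, $\cM$ contains an element with $\varrho=\varrho_*$. Moreover, there is $A_0$ such that every $F\in\cM$ with $\varrho(F)\in[\varrho_*/4,4\varrho_*]$ satisfies, after a translation along the axis,
\begin{equation}\label{4.2}
F\le A_0\jb x^{-N-2m}.
\end{equation}

\begin{lem}\label{l41}
There is $A_1\ge2A_0$ such that the following holds for every $A$. We have $\sup_{\cC_A}J\le S+o(1)$. If $f\in\cC_A$, $\varrho(f)\in[\varrho_*/4,4\varrho_*]$ and $J(f)\ge S-o(1)$, then $Tf\in\cC_{A_1}$ for large $L$.
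\end{lem}

{\bf Proof.} Take any sequence $L\to\infty$ and centered $f_L\in\cC_A$. These functions are dominated by $CA\jb x^{-d}\in L^1(\R^N)$. Along a subsequence they converge weakly-$*$ in $L^\infty$ to an axisymmetric $F\ge0$, with $\|F\|_{r_s}\le1$, $\mu(f_L)\to\mu(F)$ and $\varrho(f_L)\to\varrho(F)$. By Lemma \ref{l31}, $Gf_L\to\Gamma_0*F$ boundedly and locally uniformly. So $J(f_L)\to\int F(\Gamma_0*F)\le S$.

Under the additional assumptions $F\in\cM$. After a fixed translation, \eqref{4.2} holds and $f_L\le A'w$ for some $A'$. Thus $\mu(f_L)\le C_0$ and $\Gamma_0*F\le C_0\jb x^{-a}$, with $C_0$ independent of $A$. Where $A'\jb x^{N-d}\le1$ we apply Lemma \ref{l31}(ii), and on the remaining ball we use the uniform convergence. We get $|Gf_L|\le C_1W$ for large $L$, with $C_1$ independent of $A$. Since $\|(Gf_L)_+\|_{p+1}\ge S/2$ and $W^p\le Cw$, the lemma follows. \qed

The next lemma is an approximate Pohozaev identity.

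\begin{lem}\label{l42}
If $f\in\cC_A$ and $J(f)\ge S/2$, then
$$\varepsilon\,|\varrho(Tf)-\varrho_*|\le C\|Tf-f\|_G+CL^{-a-3}.$$
\end{lem}

{\bf Proof.} Center $f$ and put $u=Gf$, $g=Tf$. By Lemma \ref{l31}, $g\le Cw$ in $D$ and $|x||\nabla g|\le Cw$ in $B_{L/4}$. Let $\chi$ be a radial cut-off function, equal to $1$ on $B_{L/8}$ and supported in $B_{L/4}$, with $|\nabla\chi|\le C/L$. Put
$$z=\operatorname{div}(\chi g\,x)-\frac a2\chi g .$$
Then $|z|\le Cw$, so $\|z\|_G\le C$. Since $(p+1)g\nabla u=\nabla(gu)$ and $N/(p_s+1)=a/2$,
$$\int z\,Gf=\int gu\Big(\frac{\operatorname{div}(\chi x)}{p+1}-\frac a2\chi\Big)=O(|p-p_s|+L^{-N})=O(L^{-a-3}).$$
In $\int z\,Gg=-\int\chi g\,(x\cdot\nabla+\frac a2)Gg$ we may replace $Gg$ by $K*(\chi g)$. The error is $O(L^{-N})$, by Lemma \ref{l31}(i) and \eqref{3.1}. We then symmetrize and use $(x\cdot\nabla+a)\Gamma_\delta=0$ and \eqref{3.4}:
\begin{align*}
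\int z\,Gg&=-\frac12\iint(\chi g)(x)\,(\chi g)(y)\,\big[(x\cdot\nabla+a)H\big](x-y)\,dx\,dy+O(L^{-N})\\
&=-\varepsilon(a+2)\zeta(a+2)\mu(g)^2\big(\varrho(g)-\varrho_*\big)+O(L^{-a-3}).
\end{align*}
It remains to note that $|\int z\,G(g-f)|\le\|z\|_G\|g-f\|_G$. \qed

{\bf Proof of Theorem \ref{t3}}

{\it Step 1. A path of initial data.} Let
$$c_L=\sup\{\mathcal E(f):\ f\in\cC_{A_1},\ \varrho_*/4\le\varrho(f)\le4\varrho_*\}.$$
Lemma \ref{l41} gives $c_L\le S+o(1)$. Truncating an element of $\cM$ with $\varrho=\varrho_*$ gives $c_L\ge S-o(1)$. Choose a centered admissible $f$ with $\mathcal E(f)\ge c_L-L^{-a-3}$. Let $I$ be the interval of those $\lambda>0$ for which $\lambda^2\varrho(f)\in[\varrho_*/2,2\varrho_*]$. By Lemma \ref{l33}(i) there are $A_2\ge A_1$ and $C_2$ such that
\begin{equation}\label{4.3}
f_\lambda\in\cC_{A_2},\qquad|\mathcal E(f_\lambda)-c_L|\le C_2L^{-a-3}\qquad(\lambda\in I).
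\end{equation}
In particular, every $f_\lambda$ belongs to
$$\cU=\{g\in\cC_{A_2}:\ \varrho_*/3<\varrho(g)<3\varrho_*,\ J(g)\ge c_L-C_2L^{-a-3}\},$$
and $J(f_\lambda)\ge c_L+c\varepsilon$ at both endpoints of $I$.

Let $g\in\cU$. By Lemma \ref{l41}, \eqref{4.1} and Lemma \ref{l33}(ii),
\begin{equation}\label{4.4}
Tg\in\cC_{A_1},\qquad J(Tg)\ge J(g),\qquad\|Tg-g\|_G+|\varrho(Tg)-\varrho(g)|=o(1).
\end{equation}
Hence an orbit $f_\lambda^n=T^nf_\lambda$ can leave $\cU$ only by violating the condition on $\varrho$. For each $n$ the map $\lambda\mapsto f_\lambda^n$ is continuous with values in $L^s(D)$, for every $s<\infty$.

{\it Step 2. Leaving $\cU$ costs energy.} Suppose that $f^0_\lambda,\dots,f_\lambda^{n-1}\in\cU$ and $f_\lambda^n\notin\cU$. Let $k<n$ be the last index with $\varrho(f_\lambda^k)\in[\frac25\varrho_*,\frac52\varrho_*]$. For $k\le j<n$, Lemma \ref{l42} gives $\|f_\lambda^{j+1}-f_\lambda^j\|_G\ge c\varepsilon$. Also $|\varrho(f_\lambda^n)-\varrho(f_\lambda^k)|\ge\varrho_*/15$. By \eqref{4.1} and Lemma \ref{l33}(ii),
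$$J(f_\lambda^n)-J(f_\lambda^k)\ge c\varepsilon\sum_{j=k}^{n-1}\|f_\lambda^{j+1}-f_\lambda^j\|_G\ge c\varepsilon\|f_\lambda^n-f_\lambda^k\|_G\ge c'\varepsilon .$$
So we can fix $\tau>0$, independent of $L$, such that $\Lambda=c_L+\tau\varepsilon$ has two properties: an orbit stays in $\cU$ as long as $J\le\Lambda$, and $J(f_\lambda)>\Lambda$ at the endpoints of $I$.

{\it Step 3. Some orbit satisfies $J\le\Lambda$ forever.} Suppose not, and let $n(\lambda)$ be the first $n$ with $J(f_\lambda^n)>\Lambda$. If all predecessors of $f_\lambda^j$ lie in $\cU$, then $\mathcal E(f_\lambda^j)\le c_L+C_2L^{-a-3}$. This follows from \eqref{4.3} for $j=0$, and from \eqref{4.4} and the definition of $c_L$ for $j\ge1$. Since $\Psi(\varrho_*)=0$, for such $j$ we have
\begin{equation}\label{4.5}
J(f_\lambda^j)>\Lambda\quad\Longrightarrow\quad|\varrho(f_\lambda^j)-\varrho_*|\ge c .
\end{equation}
Thus the sign $\sigma(\lambda)$ of $\varrho(f_\lambda^{n(\lambda)})-\varrho_*$ is well defined. It takes opposite values at the endpoints of $I$.

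Let $n=n(\lambda)$ and let $\lambda'$ be close to $\lambda$. By continuity and \eqref{4.4}, we have $f_{\lambda'}^j\in\cU$ for $j<n$ and $J(f_{\lambda'}^n)>\Lambda$, and $\varrho(f_{\lambda'}^n)-\varrho_*$ has the sign $\sigma(\lambda)$. By \eqref{4.4} and \eqref{4.5}, the sign of $\varrho(f_{\lambda'}^j)-\varrho_*$ does not change for $n(\lambda')\le j\le n$. So $\sigma$ is locally constant on $I$, a contradiction.

{\it Step 4. Conclusion.} For the orbit found in Step 3, \eqref{4.1} gives $\|f_\lambda^{n+1}-f_\lambda^n\|_G\to0$. Since $G:L^\infty(D)\to C(\overline D)$ is compact, a subsequence converges uniformly to some $g\in\cC_{A_1}$ with $Tg=g$ and $J(g)=S+o(1)$. We center $g$. By Lemma \ref{l42} and \eqref{1.4},
$$\varrho(g)=\varrho_*+O(L^{-1})>1/3 .$$
Lemma \ref{l32} now shows that $Gg>0$ in $D$. As $\|Gg\|_{p+1}=J(g)$, the function $U_R=J(g)^{-p/(p-1)}Gg$ is a positive solution of the Dirichlet problem for $\cL u=u^p$ in $D$. It is classical by \cite{ADN}.

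Fix $L$ and put $\epsilon=L^{-a-3}$. We have $U_R\le CW$, so along a sequence $R\to\infty$ the functions $U_R$ converge in $C^{2m}_{loc}(Z)$ to a solution $u$. By Lemma \ref{l32} and \eqref{3.6}, $cL^{-2}W\le u\le CW$. This proves (i). For (ii), take $R=kL$ with a large integer $k$, and $u_k(x)=R^\beta U_R(Rx)$. This solution has period $1/k$ in $x_N$, and $\max u_k\ge cR^\beta$. The last assertion follows from \eqref{2.2}, since $\delta=L^{-2}$ is an arbitrary small number. \qed

\section{Liouville type results: Proof of Theorems \ref{t1}, \ref{t2}, \ref{t4} and \ref{t5}}

Let $u\ge0$ be continuous and satisfy $\cL u\ge u^p$ in $\mathcal D'(\R^N)$. Testing with a high power of a cut-off function and using H\"older's inequality, as in \cite{MP}, we get
\begin{equation}\label{5.1}
\int_{B_R}u^p\le CR^{N-\beta p},\qquad\int_{B_R}u\le CR^{N-\beta},
\end{equation}
with $C$ independent of $u$ and $R$. The condition $p<p_s$ means that $\ell:=2\beta-a>0$.

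{\bf Proof of Theorem \ref{t4}}

Put $f=u^p$ and $F(t)=\int_{B_t}u^{p+1}$. We show that $F(1)\le C$, with $C$ independent of $u$. Applied to $R^\beta u(R\,\cdot)$, this gives $F(R)\le CR^{-\ell}\to0$, and so $u\equiv0$.

Let $1\le s<t\le2$ and $s<\rho<(s+t)/2$. Write $u=u_1+u_2+u_3$, where
$$u_1=\Gamma*(f1_{B_\rho}),\qquad u_2=\Gamma*(f1_{B_t\setminus B_\rho}).$$
In $B_t$ we have $\cL u_3=0$, and $\|u_3\|_{L^1(B_t)}\le C$ by \eqref{5.1}. Thus $|u_3|+|\nabla u_3|\le C(t-s)^{-N-1}$ in $\overline{B_\rho}$. Since $\Gamma$ is even and homogeneous, $\int_{B_\rho}f\,(x\cdot\nabla+\frac a2)u_1=0$. Integration by parts gives the Pohozaev identity
\begin{equation}\label{5.2}
\Big(\frac N{p+1}-\frac a2\Big)F(\rho)=\frac\rho{p+1}\int_{\partial B_\rho}fu-\int_{B_\rho}f\,\Big(x\cdot\nabla+\frac a2\Big)(u_2+u_3).
\end{equation}
The coefficient on the left is positive.

Choose $\sigma\in(0,1)$ so small that $\lambda=a-1+\sigma$ satisfies $b:=\frac{p\lambda}{N-1}<1$. Define $k$ by $\frac1k=1-\frac\lambda{2(N-1)}$. Interpolation between $L^1$ and $L^{(p+1)/p}$ gives $\|f\|_{L^k(B_t)}^2\le CF(t)^b$. Put
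$$g(\tau)=\|f(\tau\,\cdot)\|_{L^k(S^{N-1})},\qquad h(\rho)=\int_{1/2}^t|\tau-\rho|^{\frac\sigma2-1}g(\tau)\,d\tau .$$
Let $x=\tau e$ and $y=\tau'e'$, with $e,e'\in S^{N-1}$ and $\tau,\tau'\in[\frac12,2]$. Then
$$|x-y|^{-a-j}\le C|\tau-\tau'|^{\sigma-1-j}|e-e'|^{-\lambda}\qquad(j=0,1).$$
By the Hardy--Littlewood--Sobolev inequality on $S^{N-1}$,
$$\iint f(\tau e)f(\tau'e')|e-e'|^{-\lambda}\,de\,de'\le Cg(\tau)g(\tau').$$
For $\tau<\rho<\tau'$ we also have $|\tau-\tau'|^{\sigma-2}\le|\tau-\rho|^{\frac\sigma2-1}|\tau'-\rho|^{\frac\sigma2-1}$. We insert these bounds in \eqref{5.2}, and estimate the contributions of $u_3$ and of $B_{1/2}$ by \eqref{5.1}:
$$F(s)\le C\big(g(\rho)h(\rho)+h(\rho)^2\big)+C(t-s)^{-N-1}\big(1+g(\rho)\big).$$
By averaging, we can choose $\rho$ with $g(\rho)+h(\rho)\le C(t-s)^{-1}\|f\|_{L^k(B_t)}$. Hence
$$F(s)\le C(t-s)^{-N-2}\big(1+F(t)^b\big)\qquad(1\le s<t\le2).$$
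We iterate this along the radii $2-2^{-j}$. Since $b<1$ and $F(2)<\infty$, we obtain $F(1)\le C$. \qed

{\bf Proof of Theorem \ref{t5}}

After a rotation the half-space is $\{x_N>0\}$. The derivatives of $u$ up to order four are bounded, by \cite{ADN}. Put $\phi=\partial_N^2u(\cdot,0)$.

We use the doubling lemma of \cite{PQS} in the following form. If $u(x)>0$ and $k>0$, there is $y$ such that $u(y)\ge u(x)$, $|y-x|\le2k\,u(x)^{-1/\beta}$, and $u\le2^\beta u(y)$ within distance $k\,u(y)^{-1/\beta}$ of $y$. If $x_Nu(x)^{1/\beta}\ge4k\to\infty$ along a sequence of bounded solutions, rescaling at $y$ would produce a nontrivial solution of (P). So Theorem \ref{t4} gives
\begin{equation}\label{5.3}
u\le Cx_N^{-\beta},
\end{equation}
with $C$ independent of $u$.

{\it Step 1. If $\phi\equiv0$, then $u\equiv0$.} As in Oswald's argument \cite{Os}, $u\ge0$ forces $\partial_N^3u\ge0$ on the boundary. So the extension of $u$ by zero satisfies $\cL u\ge u^p$ in $\mathcal D'(\R^N)$, and \eqref{5.1} holds. Since $a-\beta<a/2\le1$, we can fix $\lambda\in(0,1)$ with $\lambda>a-\beta$.

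Let $\tau_1(\xi')$ and $\tau_2(\xi')$ be the roots of $\Pi(\xi',\cdot)$ with positive imaginary part. For $x_N\ge0$ put
\begin{align*}
\varphi(x)&=\re\sum_{j=1}^2\int_{\R^{N-1}}e^{i(x'\cdot\xi'+x_N\tau_j(\xi'))}\,e^{-|\xi'|}\,|\xi'|^{\lambda+1-N}\,d\xi'\\
&=c\sum_{j=1}^2\int_{S^{N-2}}\re\big(1-ix'\cdot\xi'-ix_N\tau_j(\xi')\big)^{-\lambda}\,d\xi' .
\end{align*}
Then $\cL\varphi=0$. Moreover $\varphi>0$, because the base of the power has positive real part and $\lambda<1$. By Cauchy's formula, the sum $\sum_je^{ix_N\tau_j(\xi')}$ is smooth in $\xi'\neq0$, and its derivatives $\partial_{\xi'}^\alpha\partial_N^n$ are $O(|\xi'|^{n-|\alpha|}e^{-c|\xi'|x_N})$. Hence a smooth dyadic piece $|\xi'|\sim t$ contributes $O(t^{\lambda+n}(1+t\jb x)^{-6})$ to $D^n\varphi$. Thus $|D^n\varphi|\le C\jb x^{-\lambda-n}$ for $n\le4$. With a cut-off function $\chi_R$ at scale $R$ we obtain
$$\int u^p\varphi\chi_R\le\int u\,\cL(\varphi\chi_R)\le CR^{-4-\lambda}R^{N-\beta}\to0 .$$

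{\it Step 2. For every $\epsilon_0>0$ there are $M$ and $c$, independent of $u$, such that}
\begin{equation}\label{5.4}
u(x)\ge\epsilon_0x_N^{-\beta}\quad\Longrightarrow\quad\int_{|y'-x'|<Mx_N}\phi^2\,dy'\ge c\,x_N^{-\ell-1}.
\end{equation}
The statement is scale invariant. If it fails, there are solutions $u_j$ with $u_j(e_N)\ge\epsilon_0$ and $\int_{|y'|<j}\phi_j^2\to0$. The doubling lemma with $k=\sqrt j$ gives points $y_j=O(\sqrt j)$ with $t_j:=u_j(y_j)^{-1/\beta}\le C$. By \eqref{5.3}, $(y_j)_N\le Ct_j$. A subsequence of $t_j^\beta u_j((y_j',0)+t_j\,\cdot)$ converges, locally in $C^4$ up to the boundary, to a nontrivial bounded solution. The rescaling multiplies $\int\phi_j^2$ by $t_j^{\ell+1}\le C$. So the limit has $\phi\equiv0$, contrary to Step 1.

{\it Step 3. Energy estimate.} Let $\vartheta=\jb{x/R}^{-2N}$ and $E=\int\vartheta|D^2u|^2<\infty$. We have $|D^n\vartheta|\le C(R+|x|)^{-n}\vartheta$. Since $\vartheta$ decreases in $x_N$, Hardy's inequality and \eqref{5.3} give
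\begin{equation}\label{5.5}
\int\vartheta\Big(\frac{u^2}{x_N^4}+\frac{|\nabla u|^2}{x_N^2}+u^{p+1}\Big)\le CE .
\end{equation}
Multiply the equation by $\vartheta\,\partial_Nu$ and integrate by parts. The boundary terms add up to $\frac12\Pi(e_N)\int\vartheta\phi^2$. The integrands of the other terms are bounded by $C|\nabla\vartheta|(|D^2u|^2+u^{p+1})+C|D^2\vartheta||\nabla u||D^2u|$. So
\begin{equation}\label{5.6}
\int_{x_N=0}\vartheta\phi^2\le\frac CR\,E .
\end{equation}
Next multiply the equation by $\vartheta u$. Using the coercivity of $\cL$ on $\vartheta^{1/2}u\in H_0^2$ and interpolating the gradient terms, we get
$$E\le C\int\vartheta\,(u^{p-1}+R^{-4})\,u^2 .$$
We split this integral into three parts, with $0<\epsilon_1<1$. The set $x_N\ge\epsilon_1R$ contributes at most $C(\epsilon_1)R^{-\ell}$, by \eqref{5.3}. The set where $x_N<\epsilon_1R$ and $u<\epsilon_0x_N^{-\beta}$ contributes at most $C(\epsilon_0^{p-1}+\epsilon_1^4)E$, by \eqref{5.5}. On the remaining set, \eqref{5.3} and \eqref{5.4} bound the integrand by
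$$C\vartheta(x)\,x_N^{-\ell-N}\le C(\epsilon_0)\,x_N^{1-N}\int_{|y'-x'|<Mx_N}\vartheta(y',0)\,\phi^2\,dy' .$$
By Fubini's theorem and \eqref{5.6}, this set contributes at most $C(\epsilon_0)\epsilon_1E$. Choosing first $\epsilon_0$ and then $\epsilon_1$ small, we find $E\le CR^{-\ell}$. Letting $R\to\infty$ gives $D^2u\equiv0$, and so $u\equiv0$. \qed

{\bf Proof of Theorems \ref{t1} and \ref{t2}}

Theorem \ref{t1} follows from Theorems \ref{t3}(i) and \ref{t4}.

Let $m=2$ and $N\le6$, and suppose that (Q) has nonnegative solutions with $M_j=\max u_j=u_j(x_j)\to\infty$. As in \cite{GS2,RW}, we consider $M_j^{-1}u_j(x_j+M_j^{-1/\beta}\,\cdot)$. By \cite{ADN}, a subsequence converges to a nontrivial bounded nonnegative solution of $\cL u=u^p$, where $\cL$ is the principal part of $\mathcal A$ at $\lim x_j$. The limit is defined either in $\R^N$, or in a half-space with Dirichlet conditions. This contradicts Theorem \ref{t4} or Theorem \ref{t5}.

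Let $N\ge7$. The map
$$x\mapsto\big(x_1,\dots,x_{N-2},\,(2+x_{N-1})\cos2\pi x_N,\,(2+x_{N-1})\sin2\pi x_N\big)$$
is a diffeomorphism of $\{|x'|\le1\}\times\R/\Z$ onto the closure of a smooth bounded domain $\Omega\subset\R^N$. It carries $\cL$ to an admissible operator $\mathcal A$. Theorem \ref{t3}(ii) with $p=p_s-\epsilon$ then gives an unbounded sequence of positive solutions of (Q). This last argument applies to every $m\ge2$ and $N\ge2m+3$. \qed

\section{Appendix}

We prove the facts about $\cM$ used in Section 4. The arguments are standard. The set $\cM$ is invariant under translations along the axis and under the dilations which preserve the norm of $L^{r_s}$. We call these transformations symmetries.

\begin{lem}\label{lA}
The set $\cM$ is not empty. There is $C$ such that every $F\in\cM$ satisfies $F\le C\jb x^{-N-2m}$ after a symmetry. Consequently $\cM$ contains an element with $\varrho=\varrho_*$, and \eqref{4.2} holds.
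\end{lem}

{\bf Proof.} Let $q=p_s+1$ and $\cL_0=\Pi_0(-i\nabla)$. By duality, $S$ is the supremum of $\|u\|_q^2$ over axisymmetric $u\in\dot H^m(\R^N)$ with $\int u\,\cL_0u=1$. Let $u_j$ be a maximizing sequence. A bounded sequence in $\dot H^m$ which does not tend to $0$ in $L^q$ has, after translations and dilations, a subsequence with a nonzero weak limit \cite{Ge}. In the rescaled variables, the centers stay at bounded distance from the axis. Otherwise rotations would give arbitrarily many disjoint balls, each with a fixed amount of $L^q$ norm. So after symmetries $u_j\rightharpoonup u\ne0$. With $t=\int u\,\cL_0u\in(0,1]$, the Brezis--Lieb lemma gives $1\le t^{q/2}+(1-t)^{q/2}$. Hence $t=1$ and the convergence is strong. As $\Gamma_0\ge0$, a multiple of $|u|^{p_s}$ belongs to $\cM$.

For $F\in\cM$ put $U=\Gamma_0*F$. Equality in H\"older's inequality gives $U=SF^{1/p_s}$, and $S^{-1/2}U$ is a maximizer of the problem just considered. So every sequence of such $U$ has a subsequence which converges in $L^q$ after symmetries. It therefore suffices to prove $U\le C\jb x^{-a}$ uniformly on any precompact family in $L^q$ of nonnegative functions with
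$$U\le\mathcal I(U^{p_s}),\qquad\mathcal Ig=C|x|^{-a}*g .$$

We use regularity lifting as in \cite{CL}. Fix $s>\max\{q,\frac{Np_s}{2m}\}$. For large $M$, the function $V=U^{p_s-1}1_{\{U>M\}}$ is uniformly small in $L^{N/2m}$. By the Hardy--Littlewood--Sobolev inequality, the positive operator $g\mapsto\mathcal I(Vg)$ then has norm at most $1/2$ on $L^q$ and on $L^s$. Also $\mathcal I(U^{p_s}1_{\{U\le M\}})$ is bounded in both spaces. Iterating
$$U\le\mathcal I(VU)+\mathcal I(U^{p_s}1_{\{U\le M\}}),$$
we get $\|U\|_s\le C$, and then $U\le C$. The Kelvin transform $|x|^{-a}U(x/|x|^2)$ is an isometry of $L^q$ and preserves the inequality $U\le\mathcal I(U^{p_s})$. So the Kelvin transforms are also uniformly bounded, and $U\le C\jb x^{-a}$.

Finally, if $F\le C\jb x^{-N-2m}$ and $\|F\|_{r_s}=1$, then $\varrho(F)$ lies between two positive constants. A dilation by $\lambda$ multiplies $\varrho$ by $\lambda^2$. This gives the last assertion. \qed

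\end{document}
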